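\documentclass[12pt]{article}
\usepackage{latexsym,amsmath,amssymb}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\newtheorem{Theorem}{Theorem}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\jl}{\langle\ell\rangle}
\newcommand{\QED}{\hfill$\blacksquare$\medskip}
\begin{document}

\title{On Quasi-Periodic Motions of the Atmosphere Surrounding a Planet
Governed by the Compressible Euler Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An inviscid polytropic gas held on a solid ball by gravity has equilibria which meet the vacuum at a finite radius $R$. Makino showed that a finite sum of small linear radial oscillations approximates a true solution on a bounded time interval. We show that, after a correction of the frequencies, it approximates for all time a true solution which is smooth up to the vacuum and quasi-periodic. For one mode the solution is periodic. This holds for every adiabatic exponent $\gamma>1$, almost every $R$, any finite set of modes and every sufficiently small amplitude. In general, ``almost every $R$'' cannot be replaced by ``every $R$''.
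\end{abstract}

\section{Introduction}

The subject of this article is the system
\begin{align}
&\rho_t+u\rho_r+\rho u_r+\frac2r\rho u=0,\qquad
\rho(u_t+uu_r)+P_r=-\frac{g_0\rho}{r^2}\qquad(r\ge R_0),\nonumber\\
&P=A\rho^\gamma,\qquad \rho u|_{r=R_0}=0 \label{euler}
\end{align}
for the density $\rho$, the radial velocity $u$ and the pressure $P$ of a gas attracted by a ball of radius $R_0$. Any $\gamma>1$ is allowed. We put
$$\nu=\frac1{\gamma-1},\qquad N=2\nu+2,$$
and choose units in which $R_0=1$, $A=1/\gamma$, $g_0=\nu$. For each $R>1$ there is an equilibrium
$$\bar\rho(r)=\Big(\frac1r-\frac1R\Big)^{\nu}\quad(1\le r<R),\qquad \bar\rho(r)=0\quad(r\ge R).$$

We first recall what is known about nearby motions. Let $1<\gamma\le2$, and let $y_1$ be a finite sum of time-periodic solutions of the linearized equation. Makino \cite{M1} proved that for each $T$ and $0<\varepsilon\le\varepsilon_0(T)$ there is a smooth motion on $[0,T]$ with relative displacement $\varepsilon y_1+O(\varepsilon^2)$. He treated self-gravitating stars in \cite{M2}, and Jang \cite{Jang} proved long-time validity of the approximation for stars by weighted energy estimates. These results concern finite time intervals, as does the general theory of the physical vacuum boundary \cite{CS,JM,LXZ}. Global smooth solutions with such a boundary are known when the gas expands \cite{HJ,SS} or is damped \cite{Zeng}. Neither mechanism is present here: sound is trapped between the ground and the vacuum, and does not decay.

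In the absence of vacuum, Temple and Young \cite{TY} constructed time-periodic solutions of the one-dimensional Euler equations with a generic non-constant entropy. They asked whether mixtures of modes also persist. We obtain both periodic and mixed motions for (\ref{euler}).

Let the particle whose equilibrium position is $r\in[1,R]$ be at $r(1+y(t,r))$ at time $t$. From now on $\rho$ and $P$ denote the equilibrium quantities. As in \cite[(5)]{M1}, the problem becomes
\begin{equation}\label{eq}
y_{tt}+\mathcal N(y)=0,\qquad y|_{r=1}=0,
\end{equation}
where
$$\mathcal N(y)=\frac{(1+y)^2}{\rho r}\partial_r(PJ^{-\gamma})+\frac{\nu}{r^3(1+y)^2},\qquad J=(1+y)^2(1+y+ry_r).$$
Let $\lambda_j,\Phi_j$ be the eigenvalues and eigenfunctions of $\mathcal L=D\mathcal N(0)$. In rough terms our aim is the following.\medskip

{\bf Main Goal } {\it For almost every $R$, any modes $n_1<\dots<n_d$, any non-zero $a_1,\dots,a_d$ and all small $\varepsilon$, there is a smooth quasi-periodic solution of (\ref{eq}) with
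$$y=\varepsilon\sum_{i=1}^da_i\cos(\varpi_it+\theta_i)\Phi_{n_i}(r)+O(\varepsilon^2),\qquad \varpi_i=\sqrt{\lambda_{n_i}}+O(\varepsilon^2),$$
uniformly for $-\infty<t<\infty$, together with all derivatives.}\medskip

The density of such a motion is $\rho/J$. Hence no shock ever forms, and at the free boundary $R_F(t)=R(1+y(t,R))$ the density vanishes exactly like the $\nu$-th power of the distance, for all time. We make no assertion about the stability of these motions.

There are three difficulties. First, the nonlinearity contains second derivatives, so the KAM theorems for semilinear wave equations \cite{Kuksin,Wayne} do not apply. Linear wave equations on the circle with quasi-periodic perturbations of second order were reduced to constant coefficients by Berti, Feola, Procesi and Terracina \cite{BFPT}. Chatzikaleas and Smulevici \cite{ChS} used quasi-periodic null coordinates for that purpose. We use null coordinates too, and check that they respect both the ground and the singular vacuum boundary. What remains is a Hilbert--Schmidt perturbation.

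Second, the reduction of this perturbation gives no smoothness in $r$. We recover it by an elliptic correction. The solution, the null coordinates and the reducing operator are then improved together, in one Nash--Moser iteration with an approximate inverse in the sense of Zehnder \cite{Zehnder}. Tori and their normal dynamics are corrected simultaneously in a similar way in finite dimensions \cite{LV}.

Third, $R$ is the only external parameter. Following the degenerate KAM theory of \cite{BBM,Russmann}, we need the linear frequencies to be linearly independent as functions of $R$. We prove this for every $\gamma$ by analytic continuation beyond the physical range of $R$. We also use the familiar fact that only resonances of high order occur near a Diophantine frequency (cf.\ \cite{EFK}). No twist condition is needed.

The precise statements are in Section 3, and their proofs are in Sections 4 and 5. The two appendices concern ordinary differential equations.

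\section{Analysis of the linearized problem}

The variation of $J$ in the direction $h$ is $r^{-2}\partial_r(r^3(1+y)^2h)$. Hence
\begin{equation}\label{DN}
D\mathcal N(y)h=-\frac1{\rho r^4}\partial_r(\gamma Pr^4c^2h_r)+b_0h,\qquad c^2=(1+y)^4J^{-\gamma-1}.
\end{equation}
Since $\gamma P/\rho=1/r-1/R$ and $P_r/\rho=-\nu/r^2$, both $\mathcal N(y)$ and $b_0$ are analytic functions of $R,r,y,y_r,y_{rr}$ up to $r=R$. At $y=0$ we find
\begin{equation}\label{L}
\mathcal Ly=-\frac1{\rho r^4}(\gamma Pr^4y')'+\frac{3-\nu}{r^3}y
=-\frac1r\Big(\frac{\gamma P}{\rho^2r^2}(\rho r^3y)'\Big)'.
\end{equation}

Define $L$, $\xi$ and $Q>0$ by
$$L=\int_1^R\sqrt{\frac{\rho}{\gamma P}}\,dr,\qquad
\xi=\frac1L\int_r^R\sqrt{\frac{\rho}{\gamma P}}\,dr,\qquad
\rho r^4|dr|=Q^2\xi^{N-1}d\xi .$$
Then $\xi^2$ is an analytic coordinate on $[1,R]$, and $Q$ is analytic in $(R,\xi^2)$. We regard functions of $r$ as even functions of $\xi\in[-1,1]$. The derivative $\partial_r$ is an analytic multiple of $\xi^{-1}\partial_\xi$, which maps even $C^{s+2}$ functions to even $C^s$ functions. So smoothness in $\xi$ and smoothness in $r$ are equivalent.

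Put $y=\varepsilon v/Q$ and take $L$ as the unit of time. Then (\ref{eq}) reads
$$v_{tt}+\mathcal N_\varepsilon(v)=0,\quad v|_{\xi=\pm1}=0,\qquad
\mathcal N_\varepsilon(v)=\varepsilon^{-1}L^2Q\,\mathcal N(\varepsilon v/Q),$$
and (\ref{DN}) gives
\begin{equation}\label{DNe}
D\mathcal N_\varepsilon(v)h=-|\xi|^{1-N}\partial_\xi(|\xi|^{N-1}c^2h_\xi)+bh .
\end{equation}
Here $\mathcal N_\varepsilon(v)$, $c$ and $b$ are analytic in $\varepsilon,R,\xi^2$ and $(\xi^{-1}\partial_\xi)^kv$, $k\le2$. At $\varepsilon=0$ we have $c=1$, $b=q(R,\xi)$ and
$$\mathcal N_0=\mathcal A:=-\triangle+q,\qquad \triangle=\partial_\xi^2+\frac{N-1}{\xi}\partial_\xi .$$

We take the Friedrichs extension of $-\triangle$ in $\fX=L^2((0,1),\xi^{N-1}d\xi)$. Its eigenvalues are $\mu_j^2$, where
$$\mu_j=\pi\Big(j+\frac\nu2-\frac14\Big)+O(1/j)$$
is the $j$-th positive zero of the Bessel function $J_\nu$. Its normalized eigenfunctions $\phi_j$ are multiples of $\xi^{-\nu}J_\nu(\mu_j\xi)$. By Poisson's integral and Hankel's expansion \cite{Watson}, $\|\phi_j\|_{C^s}\le C_sj^{s+(N-1)/2}$.

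The function $h=(-\triangle)^{-1}f$ is given by $h(1)=0$ and
$$h'=-\xi\int_0^1f(t\xi)t^{N-1}dt,\qquad h''=-f+(N-1)\int_0^1f(t\xi)t^{N-1}dt .$$
Let $\mathfrak Y_a$ be the space with norm $\sup_{0<\xi\le1}\xi^a|f|$. The formulas show that $(-\triangle)^{-1}$ is bounded between the following spaces of even functions:
\begin{equation}\label{chain}
\fX\to\mathfrak Y_{N/2},\quad \mathfrak Y_a\to\mathfrak Y_{a-1}\ (1<a<N),\quad
\mathfrak Y_1\to C^0,\quad C^s\to C^{s+2}.
\end{equation}

Normalize $\Phi_j$ in $L^2(\rho r^4dr)$. Then $\psi_j=Q\Phi_j$ are the normalized eigenfunctions of $\mathcal A$, with eigenvalues $\Omega_j^2=L^2\lambda_j$.

\begin{Proposition}\label{spec}
The eigenvalues are simple and positive. Every $R_*>1$ is interior to a compact interval $I$ on which $\Omega_j>0$ is analytic, $\psi_j$ is smooth in $(R,\xi)$, and
$$\Omega_j-\pi\Big(j+\frac\nu2-\frac14\Big)=O(1/j),\qquad
\psi_j(R)-\psi_j(R_*)=O(1/j)\ \mbox{ in }\fX .$$
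The same bounds hold for each $R$-derivative of the left-hand sides.
\end{Proposition}

{\bf Proof} Simplicity follows from the Dirichlet condition at the regular end. The eigenfunctions are smooth by (\ref{chain}). By (\ref{L}),
$$\lambda_j=\int_1^R\frac{\gamma P}{\rho^2r^2}\big((\rho r^3\Phi_j)'\big)^2dr>0 .$$
As $q$ is bounded, $\Omega_j^2=\mu_j^2+O(1)$. So $\Omega_j^2(R_*)$ has distance at least $j/C$ from the rest of the spectrum. Expand the resolvent on a circle of half this radius. For $R$ in a complex disc about $R_*$ independent of $j$, the eigenvalue and its projection are holomorphic, and they vary by $O(|R-R_*|)$ and $O(|R-R_*|/j)$ respectively. Cauchy's estimates and (\ref{chain}) give the assertions.\QED

All non-resonance conditions will be derived from the next fact, which is proved in Appendix A.

\begin{Proposition}\label{indep}
For every $\gamma>1$, the functions $1,\Omega_1,\Omega_2,\dots$ of $R$ are linearly independent over $\mathbb R$ on any interval.
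\end{Proposition}

\section{Statement of the main result}

Let $\T=\mathbb R/2\pi\mathbb Z$ and $\jl=1+|\ell|$. By a {\it quasi-periodic solution} we mean a pair $(Y,\varpi)$ with $Y\in C^\infty(\T^d\times[1,R])$ and $\varpi\in\mathbb R^d$ Diophantine, such that $y=Y(\varpi t+\theta,r)$ solves (\ref{eq}) for every $\theta\in\T^d$. Given modes $n_1<\dots<n_d$ and $a\in\mathbb R^d$, put
$$Y_a(\varphi,r)=\sum_{i=1}^da_i\cos\varphi_i\,\Phi_{n_i}(r).$$

\begin{Theorem}\label{main}
Let $\gamma>1$. For almost every $R>1$ the following holds. For any $d\ge1$, any $n_1<\dots<n_d$ and any $a\in(\mathbb R\setminus\{0\})^d$, there are $\varepsilon_0>0$ and constants $C_s$ such that, for every $0<\varepsilon\le\varepsilon_0$, there is a quasi-periodic solution with
$$\|Y-\varepsilon Y_a\|_{C^s}\le C_s\varepsilon^2\quad(s=0,1,\dots),\qquad
|\varpi_i-\sqrt{\lambda_{n_i}}|\le C_0\varepsilon^2 .$$
\end{Theorem}

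{\bf Remark} Let $y_1=\sum a_i\cos(\sqrt{\lambda_{n_i}}t+\theta_i)\Phi_{n_i}$. Every derivative of $y-\varepsilon y_1$ is $O(\varepsilon^2+\varepsilon^3|t|)$. So, for these radii, the estimate of \cite[Theorem 1]{M1} holds for $|t|\le1/\varepsilon$ even without correcting the frequencies.\hfill$\square$\medskip

Theorem \ref{main} follows from a more precise result, in which the amplitudes are prescribed exactly. Let $\Gamma_K=\{a\in\mathbb R^d:0<|a|\le K\min_i|a_i|\}$.

\begin{Theorem}\label{dens}
Let $\gamma>1$. For almost every $R>1$ the following holds. For any $n_1<\dots<n_d$ and any positive integers $K,n$, there are a measurable set $\mathcal C\subset\Gamma_K$ and constants $C_s$ such that
$$\mathrm{meas}\{a\in\Gamma_K\setminus\mathcal C:|a|\le\varepsilon\}=o(\varepsilon^n)\qquad(\varepsilon\to0),$$
and for each $a\in\mathcal C$ there is a quasi-periodic solution with
\begin{equation}\label{bounds}
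\|Y-Y_a\|_{C^s}\le C_s|a|^2\quad(s=0,1,\dots),\qquad|\varpi_i-\sqrt{\lambda_{n_i}}|\le C_0|a|^2 .
\end{equation}
Moreover $Y-Y_a$ is orthogonal in $L^2(\rho r^4d\varphi\,dr)$ to all $e^{\pm\ii\varphi_i}\Phi_{n_i}$.
\end{Theorem}

To deduce Theorem \ref{main}, take $K$ so large that $a$ is interior to $\Gamma_K$, and take $n=2d$. For small $\varepsilon$, the ball of radius $\varepsilon^2$ about $\varepsilon a$ must meet $\mathcal C$.

The next proposition, proved in Appendix B, shows that exceptional radii do occur.

\begin{Proposition}\label{sharp}
For every $R>1$ sufficiently close to $1$ there is $\gamma\in(5/4,4/3)$ for which the conclusion of Theorem \ref{main} is false with $d=1$, $n_1=1$.
\end{Proposition}

We now set up the equations to be solved. Fix the modes, the number $K$, and an interval $I$ as in Proposition \ref{spec}. For $a\in\Gamma_K$ put
$$\varepsilon=|a|,\qquad v_0=\varepsilon^{-1}QY_a,\qquad \omega^0=(\Omega_{n_1},\dots,\Omega_{n_d}).$$
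All constants below are uniform in $a/|a|$ and in $R\in I$. Let $\mathbb M=\T^d\times[-1,1]$ and $D_\omega=\omega\cdot\partial_\varphi$.\medskip

\textbullet\ {\it The wave equation.} We seek $\omega\in\mathbb R^d$ and a real function $v$ on $\mathbb M$, even in $\varphi$ and in $\xi$ and vanishing at $\xi=\pm1$, such that
$$\fP_1:=D_\omega^2v+\mathcal N_\varepsilon(v)=0 .$$
Then $Y=\varepsilon v/Q$ and $\varpi=\omega/L$. We write $\mathcal P=D_\omega^2+D\mathcal N_\varepsilon(v)$.\medskip

\textbullet\ {\it The null coordinates.} We seek $m\in\mathbb R$ near $1$ and a small real function $w$ on $\mathbb M$, with $w(\varphi,1)=w(\varphi,-1)$, such that
$$\fP_2:=D_\omega w-c(1+w_\xi)+m=0 .$$
Whether or not this equation holds, write $w=m\alpha+\beta$ with $\alpha$ even and $\beta$ odd in $\xi$. Then $\beta(\varphi,\pm1)=0$, so
$$\Psi(\varphi,\xi)=(\varphi+\omega\alpha,\ \xi+\beta)$$
is a diffeomorphism of $\mathbb M$ commuting with $\xi\mapsto-\xi$. Put
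$$T_\pm=D_\omega\pm c\,\partial_\xi,\qquad \varrho_\pm=1+T_\pm\alpha,\qquad\varrho=\varrho_+\varrho_- .$$
Define a smooth positive function $p$, even in $\xi$, by
$$p^2\circ\Psi=\varrho\,(1+\beta/\xi)^{1-N}/\det\Psi' .$$
Thus $\Psi$ carries the measure $\varrho|\xi|^{N-1}d\varphi\,d\xi$ to $p^2|\xi|^{N-1}d\varphi\,d\xi$. The operators
$$\mathcal Rh=(h/p)\circ\Psi,\qquad \mathcal R^*g=p\cdot\big((g/\varrho)\circ\Psi^{-1}\big)$$
are adjoint to each other for the weight $|\xi|^{N-1}$. Finally let
\begin{gather*}
\Box=D_\omega^2-m^2\triangle,\qquad V=(b/\varrho)\circ\Psi^{-1}-p^{-1}\Box p-m^2q,\\
\mathcal P_*=D_\omega^2+m^2\mathcal A+V .
\end{gather*}

\begin{Lemma}\label{null}
Put $e_-=(\fP_2/\varrho_-)\circ\Psi^{-1}$ and $e_+(\varphi,\xi)=e_-(\varphi,-\xi)$. Then
\begin{equation}\label{Tpm}
T_\pm(f\circ\Psi)=\varrho_\pm\cdot\big(D_\omega f\pm(m-e_\pm)f_\xi\big)\circ\Psi .
\end{equation}
If $h=pf$ is smooth and even in $\xi$, then
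$$\mathcal R^*\mathcal P\mathcal Rh=\mathcal P_*h-\frac1pD_\omega(p^2E_1f_\xi)
-\frac1p\Big(\partial_\xi+\frac{N-1}\xi\Big)\big(p^2E_1D_\omega f+p^2E_2f_\xi\big),$$
where $E_1=(e_+-e_-)/2$ is odd and $E_2=e_+e_--m(e_++e_-)$ is even in $\xi$.
\end{Lemma}

{\bf Proof} We have $\fP_2=m\varrho_-+T_-(\xi+\beta)$. The chain rule gives (\ref{Tpm}) for $T_-$, and reflection in $\xi$ gives it for $T_+$. By (\ref{DNe}), $\mathcal P$ is the symmetric operator with quadratic form $\int(-T_+g\,T_-g+bg^2)|\xi|^{N-1}$. For $g=f\circ\Psi$ this form equals
$$\int\Big(-(D_\omega f)^2+(m^2+E_2)f_\xi^2+2E_1f_\xi D_\omega f+\big((b/\varrho)\circ\Psi^{-1}\big)f^2\Big)p^2|\xi|^{N-1}.$$
Integrate by parts, and use
$$D_\omega(p^2D_\omega f)-m^2\Big(\partial_\xi+\frac{N-1}\xi\Big)(p^2f_\xi)=p\,\Box(pf)-pf\,\Box p .$$
\QED

The function divided by $\xi$ in the lemma is odd. So the error term is smooth, and it vanishes when $\fP_2=0$.\medskip

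\textbullet\ {\it The reduction to constant coefficients.} Let $j,k$ run over $\mathbb Z\setminus\{0\}$, with $\Omega_{-j}=-\Omega_j$ and $\psi_{-j}=\psi_j$. Let $\ell_{\pm n_i}$ be $\pm$ the $i$-th unit vector of $\mathbb Z^d$, and let $\ell_j=0$ for the other $j$. Define $\mathsf J(\varphi):\fX\to l^2$, $\mathsf K(\varphi):l^2\to\fX$ and $\Lambda$ by
\begin{gather*}
(\mathsf Jg)_j=e^{-\ii\ell_j\cdot\varphi}(g|\psi_j)_\fX,\qquad
\mathsf Kz=\sum_j\frac{e^{\ii\ell_j\cdot\varphi}z_j}{2\ii m\Omega_j}\psi_j,\\
\Lambda=\mathrm{diag}\big(\ii(\omega\cdot\ell_j-m\Omega_j)\big).
\end{gather*}
Put $\mathsf Mf=D_\omega(\mathsf Kf)+\frac12\mathsf J^*f$. We have $\mathsf{KJ}=0$ and $\mathsf J^*\mathsf J=2$. Together with the factorization $D_\omega^2+m^2\Omega_j^2=(D_\omega+\ii m\Omega_j)(D_\omega-\ii m\Omega_j)$, this gives
\begin{equation}\label{first}
\mathsf{MJ}=1,\qquad \mathcal P_*\mathsf K=\mathsf M(D_\omega+\Lambda+\mathsf JV\mathsf K).
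\end{equation}

Let $\mathfrak H$ be the space of complex Hilbert--Schmidt matrices. Let $\mathfrak H^1$ be the subalgebra with norm $(\sum\langle j-k\rangle^2|W_{jk}|^2)^{1/2}$; its elements preserve the domain of $\Lambda$. By Proposition \ref{spec}, $\mathsf J$ is bounded, $\mathsf K$ is Hilbert--Schmidt, and $W\mapsto[\Lambda,W]$ is bounded from $\mathfrak H^1$ to $\mathfrak H$. The same is true of their $R$-derivatives.

Group the indices into blocks labelled by $\mathbb J=\mathbb Z\setminus\{\pm n_1,\dots,\pm n_d\}$. Block $0$ is $\{\pm n_1,\dots,\pm n_d\}$, and block $j\ne0$ is $\{j\}$. For $z:\T^d\to l^2$, let $[z]\in\mathbb C^{2d}$ be the mean over $\T^d$ of the components of $z$ in block $0$.

We seek $U=1+W$, with $W:\T^d\to\mathfrak H^1$, and a constant block diagonal matrix $Z\in\mathfrak H$, such that
$$\fP_3:=D_\omega W+[\Lambda,W]+\mathsf JV\mathsf KU-UZ=0 .$$
In any case we have
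\begin{equation}\label{red}
(D_\omega+\Lambda+\mathsf JV\mathsf K)(Uz)=U(D_\omega+\Lambda+Z)z+\fP_3z .
\end{equation}

Altogether, we want a zero of $\fP=(\fP_1,\fP_2,\fP_3)$ of the form
$$X=(v,\omega,w,m,W,Z)\in X_0+\mathfrak E_0,\qquad X_0=(v_0,\omega^0,0,1,0,0).$$
Here $\mathfrak E_0$ is the space of smooth $\hat X=(\hat v,\hat\omega,\hat w,\hat m,\hat W,\hat Z)$ which obey the linear conditions listed above and the normalization $[\mathsf J\hat v]=0$. Note that $\fP(X_0)=0$ when $\varepsilon=0$.

\section{Proof of the main result}

\subsection{Norms}

All objects are $C^{k_*}$ functions of $R$, where $k_*$ is the integer of Lemma \ref{meas} below. We put
$$\|f\|_s=\max_{i\le k_*}\|\partial_R^if\|_{C^s},$$
which is a function of $R$. For $v,w,\fP_1,\fP_2$ we use $C^s(\mathbb M)$. For $W$ we use $C^s(\T^d;\mathfrak H^1)$, and for $Z$ and $\fP_3$ we use $C^s(\T^d;\mathfrak H)$.

The map $\fP$ is built from nonlinear differential operators, division of odd functions by $\xi$, bounded multilinear maps, and composition and inversion of diffeomorphisms near the identity. These are smooth tame maps \cite[II.2]{Hamilton}, and $k_*$ differentiations in $R$ cost a fixed number of derivatives. Consequently, if $s_0$ is large and $\varepsilon$, $\|X-X_0\|_{s_0}$ are small, then
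\begin{align}
&\|\fP(X)\|_s\le C_s(\varepsilon+\|X-X_0\|_{s+s_0}),\label{T1}\\
&\|D\fP(X)\hat X\|_s\le C_s(\|\hat X\|_{s+s_0}+\|X\|_{s+s_0}\|\hat X\|_{s_0}),\label{T2}\\
&\|\fP(X+\hat X)-\fP(X)-D\fP(X)\hat X\|_0\le C\|\hat X\|_{s_0}^2.\label{T3}
\end{align}
In (\ref{T3}), $\|\hat X\|_{s_0}$ is also assumed small.

On $\mathfrak E_0$ there are smoothing operators $S_\Theta$, $\Theta\ge1$, with
$$\|S_\Theta f\|_{s+t}\le C_{s,t}\Theta^t\|f\|_s,\qquad\|(1-S_\Theta)f\|_s\le C_{s,t}\Theta^{-t}\|f\|_{s+t}.$$
To construct them, extend across $\xi=\pm1$, mollify, and project back to $\mathfrak E_0$. The projection takes the even part of $\hat v$, subtracts $\hat v|_{\xi=1}$, and then removes the components along $\cos\varphi_i\,\psi_{n_i}$. From $\hat w$ it subtracts $\frac\xi2(\hat w|_{\xi=1}-\hat w|_{\xi=-1})$. It is bounded in every norm.

\subsection{Small divisors}

Let $B_j$, $j\in\mathbb J$, be the blocks of $\Lambda+Z$. The {\it divisors of index} $\ell\in\mathbb Z^d$ {\it and height} $n\in\mathbb Z$, where $(\ell,n)\neq(0,0)$, are the following linear maps:
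\begin{align*}
\mbox{(a)}\quad&\ii(\omega\cdot\ell-\pi mn);\\
\mbox{(b)}\quad&\ii\omega\cdot\ell+B_j,\qquad n=j;\\
\mbox{(c)}\quad&F\mapsto\ii(\omega\cdot\ell)F+B_jF-FB_k,\qquad n=j-k .
\end{align*}
Each divisor $\mathsf D$ acts in dimension at most $4d^2$. By Proposition \ref{spec}, uniformly for $X$ near $X_0$,
\begin{equation}\label{div}
\mathsf D=\ii(\omega\cdot\ell-\pi mn)+O(1)\quad\mbox{in }C^{k_*}.
\end{equation}

Let $\mathsf d_\ell(X,R)$ be the infimum of $1$ and of the least singular values of all divisors of index $\ell$. By (\ref{div}), only heights $|n|\le C\jl$ matter. Hence
\begin{equation}\label{lip}
|\mathsf d_\ell(X,R)-\mathsf d_\ell(X',R')|\le C\jl\Big(\sup_I\|X-X'\|_0+|R-R'|\Big).
\end{equation}

\begin{Lemma}\label{meas}
There are $k_*\ge2$ and $\vartheta>0$ such that, if $\sup_I\|X-X_0\|_0\le1/C$ and $|\ell|\ge C$, then
$$\mathrm{meas}\{R\in I:\mathsf d_\ell(X,R)<t\}\le C|\ell|^2t^\vartheta\qquad(0<t\le1).$$
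\end{Lemma}

{\bf Proof} Consider the functions $f=(x\cdot\omega^0-\pi x_0)^{d'}$ of $R$, where $(x,x_0)$ is a unit vector of $\mathbb R^{d+1}$ and $1\le d'\le4d^2$. They are analytic, and none vanishes identically, by Proposition \ref{indep}. By compactness there is $k_0\ge1$ such that $\max_{0\le i\le k_0}|f^{(i)}|\ge1/C$ on $I$ for all of them. Put $k_*=k_0+1$.

A real function which has such a lower bound and is bounded in $C^{k_0+1}(I)$ satisfies $\mathrm{meas}\{|f|\le t\}\le Ct^{1/k_0}$ \cite[Theorem 17.1]{Russmann}. By (\ref{div}), this applies to the real part of $\det\big(\mathsf D/(\ii|(\ell,n)|)\big)$, which is $C^{k_*}$-close to one of the $f$. So any single divisor has a singular value below $t$ only on a set of measure at most $Ct^{1/k_0}$.

For $j\ne0$ write
$$B_j=-\ii\pi m\Big(j+\Big(\frac\nu2-\frac14\Big)\mathrm{sgn}\,j\Big)+\zeta_j .$$
Since $Z\in C^1(I;\mathfrak H)$, Proposition \ref{spec} gives
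$$\sum_j\sup_I|\zeta_j|^2\le C\sum_j\int_I(|\zeta_j|^2+|\partial_R\zeta_j|^2)dR\le C .$$
Put $t_1=t^{1/(3k_0)}\ge t$. At most $Ct_1^{-2}$ indices have $\sup|\zeta_j|>t_1$. If $jk>0$ and neither $j$ nor $k$ is such an index, the divisor (c) is within $2t_1$ of the divisor (a) of the same height. It can then be smaller than $t$ only where the latter is smaller than $3t_1$.

There remain at most $C|\ell|^2t_1^{-2}$ divisors of height $|n|\le C|\ell|$. The measure in question is therefore at most
$$C|\ell|t_1^{1/k_0}+C|\ell|^2t_1^{-2}t^{1/k_0},$$
and we may take $\vartheta=1/(3k_0^2)$.\QED

\subsection{The iteration}

Fix $\tau\ge1$ and $0<\kappa\le1/4$. The following lemma is proved in Section 5.

\begin{Lemma}\label{step}
There are $s_0$, $\sigma$ and $\delta_0>0$ with the following property. Let $\Theta\ge2$, $0<\eta\le1$ and $\varepsilon\le\delta_0$. Suppose that, on a relatively open subset of $I$,
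\begin{gather}
\|X-X_0\|_{s_0}\le\delta_0,\quad \|X\|_{s+s_0}\le M_s\Theta^s,\quad\|\fP(X)\|_s\le M_s\eta\Theta^s\quad(s\ge0),\label{H1}\\
\mathsf d_\ell(X,R)\ge\kappa\jl^{-\tau}\qquad(|\ell|\le\Theta^{5/4}).\label{H2}
\end{gather}
Then on this set there is $\hat X\in\mathfrak E_0$, independent of the choice of $\eta$ and $(M_s)$, such that for all $s$ and $n$
$$\|\hat X\|_s\le C_s\eta\Theta^{s+\sigma},\qquad
\|\fP(X)+D\fP(X)\hat X\|_0\le C_n\Theta^\sigma(\eta^2+\eta\Theta^{-n}).$$
The constants $C_s,C_n$ depend on $(M_s)$, but not on $X,\Theta,\eta,\varepsilon$ or the open set.
\end{Lemma}

Put
$$\sigma'=s_0+\sigma+\tfrac54k_*(\tau+2),\quad \mathsf b=16\sigma',\quad
\Theta_{k+1}=\Theta_k^{5/4},\quad\delta=\varepsilon\Theta_0^{\mathsf b+1}.$$
We choose first $\Theta_0$ large, and then $\varepsilon$ so small that $\delta$ is small.

Start from $X_0$ and $\mathcal G_{-1}=O_{-1}=I$. Given $X_k$ on $I$, let
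$$\mathcal G_k=\{R\in\mathcal G_{k-1}:\mathsf d_\ell(X_k,R)\ge2\kappa\jl^{-\tau}\mbox{ for }|\ell|\le\Theta_{k+1}\}.$$
Let $O_k$ and $O_k'$ be its open neighbourhoods in $I$ of radii $r_k=\Theta_{k+1}^{-\tau-2}$ and $2r_k$. Then $O_k'\subset O_{k-1}$. By (\ref{lip}), condition (\ref{H2}) holds on $O_k'$ with $\Theta=\Theta_k$. Take a cut-off $\chi_k(R)$ supported in $O_k'$, equal to $1$ on $O_k$, with $|\partial_R^i\chi_k|\le Cr_k^{-i}$. Let $\hat X_k$ be given by Lemma \ref{step} on $O_k'$, and set
$$X_{k+1}=X_k+S_{\Theta_{k+1}}(\chi_k\hat X_k).$$
We claim that
\begin{align}
\|\fP(X_k)\|_0&\le\delta\Theta_k^{-\mathsf b}&&\mbox{on }O_{k-1},\label{I1}\\
\|\chi_k\hat X_k\|_{s_0}&\le\delta\Theta_k^{-\mathsf b/2}&&\mbox{on }I.\label{I2}
\end{align}

For $k=0$, (\ref{I1}) follows from (\ref{T1}). Assume (\ref{I1}) for $k$, and (\ref{I2}) for all smaller indices. Then
$$\|X_k-X_0\|_{s+s_0}\le C_s\delta\Theta_k^s,$$
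where $C_s$ depends only on the smoothing operators. By (\ref{T1}), $\|\fP(X_k)\|_{4s}\le C_s\delta\Theta_k^{4s}$. Interpolating this with (\ref{I1}) gives (\ref{H1}) with
$$\eta=\delta\Theta_k^{-3\mathsf b/4},$$
and with $M_s$ independent of $k$, $\Theta_0$ and $\varepsilon$. Hence $\|\chi_k\hat X_k\|_{s_0}\le C\eta\Theta_k^{\sigma'}$, which implies (\ref{I2}).

We also have $\|(1-S_{\Theta_{k+1}})\hat X_k\|_{s_0}\le C_t\eta\Theta_k^{\sigma'-t/4}$ for every $t$. So on $O_k$, Lemma \ref{step}, (\ref{T2}) and (\ref{T3}) give, for $n\ge\mathsf b$,
$$\|\fP(X_{k+1})\|_0\le C_n\Theta_k^{2\sigma'}(\eta^2+\eta\Theta_k^{-n})
\le C\delta\Theta_k^{-11\mathsf b/8}=C\delta\Theta_{k+1}^{-11\mathsf b/10}.$$
This closes the induction.

The same computation improves (\ref{I1}) afterwards. If (\ref{I1}) holds for all $k$ with an exponent $\mathsf b'\ge\mathsf b$, up to a constant factor, then it holds with the exponent $11\mathsf b'/10$. So it holds with every exponent, and $\|X_{k+1}-X_k\|_s\le C_{s,n}\delta\Theta_k^{-n}$ for all $s,n$. Thus $X_k$ converges on $I$ to a smooth $X_\infty$, and
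\begin{equation}\label{lim}
\|X_\infty-X_0\|_s\le C_s\varepsilon\qquad(s\ge0).
\end{equation}
We have $\fP(X_\infty)=0$ on $\bigcap_k\mathcal G_k$. By (\ref{I2}), $\|X_\infty-X_k\|_0\le C\delta\Theta_k^{-\mathsf b/2}$. Hence (\ref{lip}) shows that $\bigcap_k\mathcal G_k$ contains every $R$ for which
\begin{equation}\label{good}
\mathsf d_\ell(X_\infty,R)\ge3\kappa\jl^{-\tau}\qquad\mbox{for all }\ell .
\end{equation}

For such $R$ the vector $\omega$ is Diophantine, by the divisors (a) of height $0$. Further, by (\ref{lim}), $\mathcal N_\varepsilon(v)-\mathcal Av$ equals $\varepsilon$ times a quadratic expression in $v_0$, plus $O(\varepsilon^2)$. The quadratic expression is orthogonal to $\cos\varphi_i$. Testing $\fP_1=0$ with $\cos\varphi_i\,\psi_{n_i}$ therefore gives
$$(\Omega_{n_i}^2-\omega_i^2)\,a_i/|a|=O(\varepsilon^2).$$
So (\ref{good}) yields a quasi-periodic solution which satisfies (\ref{bounds}) and the orthogonality condition.

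\subsection{Proof of Theorem \ref{dens}}

At $X_0$ we have $B_0=0$. So each divisor is $\ii$ times a non-trivial real linear combination of $1,\Omega_1,\Omega_2,\dots$. By Proposition \ref{indep}, none vanishes outside a countable set of $R$. For fixed index and height, the divisors (c) tend to the divisor (a) as $|j|\to\infty$. Hence $\mathsf d_\ell(X_0,R)>0$ for all $\ell$, outside that countable set.

Put $\tau_0=(d+3)/\vartheta$. By Lemma \ref{meas} and the Borel--Cantelli lemma, almost every $R\in I$ belongs to one of the sets
$$\mathcal D_\kappa=\{R\in I:\mathsf d_\ell(X_0,R)\ge4\kappa\jl^{-\tau_0}\mbox{ for all }\ell\},\qquad\kappa=\tfrac14,\tfrac15,\dots.$$

Given $n$ and $\kappa$, run the iteration with $\tau=(d+2+n(\tau_0+1))/\vartheta\ge\tau_0$. If $R\in\mathcal D_\kappa$, then (\ref{lip}) and (\ref{lim}) give the inequality in (\ref{good}) for $|\ell|\le\ell_*:=C^{-1}\varepsilon^{-1/(\tau_0+1)}$. By Lemma \ref{meas}, the set of $R\in\mathcal D_\kappa$ at which (\ref{good}) fails has measure at most
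\begin{equation}\label{bad}
C\sum_{|\ell|>\ell_*}|\ell|^{2-\tau\vartheta}\le C\varepsilon^n=C|a|^n .
\end{equation}
This holds for all $a\in\Gamma_K$ with $|a|\le\varepsilon_1$, for some $\varepsilon_1>0$.

Let $\mathcal E$ be the set of $(R,a)\in I\times\Gamma_K$ for which there is a quasi-periodic solution satisfying the orthogonality condition, (\ref{bounds}) with the constants just obtained, and $|L\varpi\cdot\ell|\ge\kappa\jl^{-\tau}$ for $\ell\neq0$. By the Arzel\`a--Ascoli theorem, $\mathcal E$ is relatively closed, hence measurable. By (\ref{bad}),
$$\int_{\mathcal D_\kappa}\int_{a\in\Gamma_K,\ |a|\le\varepsilon_1,\ (R,a)\notin\mathcal E}|a|^{-n}\,da\,dR<\infty .$$
So the inner integral is finite for almost every $R\in\mathcal D_\kappa$. For these $R$, the set $\mathcal C=\{a:(R,a)\in\mathcal E\}$ has the required properties. Only countably many choices of $I$, of the modes, and of $K,n,\kappa$ are involved. This proves Theorem \ref{dens}, granted Lemma \ref{step}.\QED

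\section{Approximate solutions of the linearized equations}

In this section we prove Lemma \ref{step}. The system $D\fP(X)\hat X=-\fP(X)$ is triangular. We find first $(\hat v,\hat\omega)$, then $(\hat w,\hat m)$, and last $(\hat W,\hat Z)$.

\subsection{Notations}

For a function $f$ on $\mathbb M$ we write $f\in\cS(\eta)$ if
$$\|f\|_s\le C_s\eta\Theta^{s+\sigma}\qquad\mbox{for all }s .$$
Here $\sigma$ may grow from line to line, but it depends only on $d,N,k_*,\tau$. For functions on $\T^d$ with values in a Banach space $\mathfrak Y$, the class $\cS(\eta;\mathfrak Y)$ is defined in the same way. We write $f\simeq g$ if $f-g\in\cS(\eta^2+\eta\Theta^{-n})$ for every $n$, with $\sigma$ independent of $n$. The corresponding relation for $\mathfrak Y$-valued functions is written ``$f\simeq g$ in $\mathfrak Y$''.

The coefficients $v,c,b,\varrho_\pm^{\pm1},p^{\pm1},\Psi^{\pm1},V,U^{\pm1}$ are tame functions of $X$. If $s_0$ is large, (\ref{H1}) implies that each of them satisfies
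\begin{equation}\label{coef}
\|\cdot\|_{s+1}\le C_s\Theta^s .
\end{equation}
By the Leibniz and chain rules, $\cS(\eta)\cS(\eta')\subset\cS(\eta\eta')$, and $\cS(\eta)$ is preserved by differentiation, by division of odd functions by $\xi$, by multiplication with the coefficients, and by composition with $\Psi^{\pm1}$.

The classes are also preserved by Fourier multipliers in $\varphi$ which are $O(\jl^\sigma)$ together with $k_*$ derivatives in $R$, since these lose at most $\sigma+d+1$ derivatives. By (\ref{div}) and (\ref{H2}), a divisor of index $|\ell|\le\Theta^{5/4}$ and height $n$ satisfies
\begin{equation}\label{inv}
\|\partial_R^i\mathsf D^{-1}\|\le C\jl^\sigma/\langle n\rangle\qquad(i\le k_*).
\end{equation}

Let $\Pi$ be the Fourier truncation to $|\ell|\le\Theta^{5/4}$. If $f\in\cS(\eta)$, then
$$\|(1-\Pi)f\|_s\le C\Theta^{-5t/4}\|f\|_{s+t+d+1}\le C_{s,t}\eta\Theta^{s+\sigma-t/4}$$
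for every $t$. Thus $\Pi f\simeq f$, and likewise for $\mathfrak Y$-valued functions.

\subsection{Elliptic correction}

The reduction (\ref{red}) only produces solutions with errors in $\fX$. The next proposition makes both the solution and the error smooth in $\xi$.

\begin{Proposition}\label{ell}
Let $g\in\cS(\eta)$ be even in $\xi$. Let $h\in\cS(\eta;\fX)$ take values in the domain of $\triangle$, and suppose that $\mathcal P_*h\simeq g$ in $\fX$. Then there is $h_*\in\cS(\eta)$, even in $\xi$ and zero at $\xi=\pm1$, such that
$$h_*\simeq h\ \mbox{ in }\fX,\qquad\mathcal P_*h_*\simeq g .$$
\end{Proposition}

{\bf Proof} Write $\mathcal P_*=\Box+V_*$ with $V_*=V+m^2q$. Let $G$ multiply $e^{\ii\ell\cdot\varphi}\phi_j$ by $C_1\jl^2$ if $j\le C_1\jl$, and by $0$ otherwise. By the bounds for $\|\phi_j\|_{C^s}$, the operator $G$ maps $\cS(\eta';\fX)$ into $\cS(\eta')$ for any $\eta'$.

If $C_1$ is large, the eigenvalues of $\Box+G$ exceed both $(\jl^2+j^2)/C$ and $1+2\sup|V_*|$. Then $\mathcal P_*+G$ is an isomorphism, with uniform bounds, from the space
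$$\Big\{f:\sum(\jl^2+j^2)^2|f_{\ell j}|^2<\infty\Big\}$$
onto $L^2(\T^d;\fX)$. Its $R$-derivatives are bounded between the same spaces, and its commutator with $\partial_\varphi$ is $\partial_\varphi V_*$. By (\ref{coef}) and Sobolev's inequality on $\T^d$, its inverse preserves $\cS(\eta';\fX)$. Define
$$h_*=(\mathcal P_*+G)^{-1}(g+Gh)\in\cS(\eta;\fX).$$
Then $h-h_*=(\mathcal P_*+G)^{-1}(\mathcal P_*h-g)\simeq0$ in $\fX$. Therefore
$$\mathcal P_*h_*-g=G(h-h_*)\simeq0 .$$
In particular $g':=\mathcal P_*h_*\in\cS(\eta)$. Now use the identity
$$h_*=m^{-2}(-\triangle)^{-1}(g'-D_\omega^2h_*-V_*h_*)$$
and (\ref{chain}). After a number of steps depending only on $N$, we get $h_*\in\cS(\eta;C^0)$. Each further step gains two derivatives in $\xi$. It costs a factor $\Theta^2$, by (\ref{coef}). So $h_*\in\cS(\eta)$.\QED

\subsection{The wave equation}

Let $g=-\fP_1\in\cS(\eta)$. We have to solve
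\begin{equation}\label{lin1}
\mathcal P\hat v+2(\hat\omega\cdot\partial_\varphi)D_\omega v\simeq g,\qquad[\mathsf J\hat v]=0 .
\end{equation}
For the moment we allow complex values and ignore parity in $\varphi$. For $x=(\hat\omega,x')\in\mathbb C^{2d}$ put
$$\mathsf Gx=2(\hat\omega\cdot\partial_\varphi)D_\omega v+\sum_ix_i'\sin\varphi_i\,\psi_{n_i},\qquad
f=U^{-1}\mathsf J\mathcal R^*(g-\mathsf Gx).$$
Using the divisors (b), solve
$$(D_\omega+\Lambda+Z)z'=\Pi f-[f],\qquad \Pi z'=z',\qquad[z']=0 .$$
For a constant vector $z^0\in\mathbb C^{2d}$ in block $0$, put $z=z'+z^0$ and $h=\mathsf KUz$. By (\ref{inv}), $z$ takes values in the domain of $\Lambda$. So $h$ takes values in the domain of $\triangle$.

We determine $(x,z^0)$ from the $4d$ linear equations
\begin{equation}\label{fin}
B_0z^0-[f]=0,\qquad[\mathsf J\mathcal Rh]=0 .
\end{equation}
The components of $[\mathsf J\mathcal Rh]$ are the pairings of $h$ with the smooth functions $\mathcal R^*(e^{\pm\ii\varphi_i}\psi_{n_i})$. So they, and their $R$-derivatives, require no smoothness of $h$ in $\xi$. If $s_0$ is large in terms of $\tau$, the matrix of (\ref{fin}) is
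$$\begin{pmatrix}A_1+O(\delta_0)&O(\delta_0)\\O(\kappa^{-1})&A_2+O(\delta_0)\end{pmatrix},$$
where $A_2=\mathrm{diag}(1/(2\ii\Omega_j))$ on block $0$, and
$$A_1x=\Big[\mathsf J\sum_i\Big(-2\Omega_{n_i}\frac{a_i}{|a|}\hat\omega_i\cos\varphi_i+x_i'\sin\varphi_i\Big)\psi_{n_i}\Big].$$
The matrix $A_1$ has a bounded inverse because $a\in\Gamma_K$. So the whole matrix has a bounded inverse when $\delta_0$ is small. Its $R$-derivatives are $O(\Theta^\sigma)$. It follows that $x,z^0\in\cS(\eta)$, $z\in\cS(\eta;l^2)$ and $h\in\cS(\eta;\fX)$.

By (\ref{fin}), $(D_\omega+\Lambda+Z)z=\Pi f$. Then (\ref{first}) and (\ref{red}) give
$$\mathcal P_*h=\mathsf M(U\Pi f+\fP_3z)\simeq\mathsf MUf=\mathcal R^*(g-\mathsf Gx)\quad\mbox{in }\fX .$$
Let $h_*$ be given by Proposition \ref{ell}. Since $\fP_2\in\cS(\eta)$, the error term of Lemma \ref{null} applied to $h_*$ is in $\cS(\eta^2)$. Hence
$$\mathcal P\mathcal Rh_*+\mathsf Gx\simeq g,\qquad[\mathsf J\mathcal Rh_*]\simeq0 .$$

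The operator $\mathcal P$ commutes with complex conjugation and with $\varphi\mapsto-\varphi$. The functions $g$ and $\partial_{\varphi_i}D_\omega v$ are real and even in $\varphi$. We therefore replace $\hat\omega$ by its real part, and $\mathcal Rh_*$ by its real, $\varphi$-even part. This removes the terms $x_i'\sin\varphi_i\,\psi_{n_i}$. Finally we subtract the components along $\cos\varphi_i\,\psi_{n_i}$, which are $\simeq0$. The result is a function $\hat v\in\cS(\eta)$ which satisfies (\ref{lin1}) and the conditions defining $\mathfrak E_0$.

\subsection{The other two equations}

Once $(\hat v,\hat\omega)$ is known, the second equation reads
$$T_-\hat w+\hat m\simeq g_2,$$
where $g_2$ is real and belongs to $\cS(\eta)$ by (\ref{T2}). Put $F=((g_2-\hat m)/\varrho_-)\circ\Psi^{-1}$, and choose $\hat m\in\mathbb R$ so that $\int_{\mathbb M}F\,d\varphi\,d\xi=0$. Then $\hat m,F\in\cS(\eta)$. We solve
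$$(D_\omega-m\partial_\xi)f=\Pi F,\qquad f(\varphi,1)=f(\varphi,-1).$$
With $k_\ell=\omega\cdot\ell/m$, the Fourier coefficients for $|\ell|\le\Theta^{5/4}$ are
$$f_\ell(\xi)=e^{\ii k_\ell\xi}\Big(f_\ell^0-\frac1m\int_{-1}^\xi e^{-\ii k_\ell\xi'}F_\ell(\xi')d\xi'\Big).$$
For $\ell=0$ we take $f_0^0=0$, and the boundary condition holds by the choice of $\hat m$. For $\ell\ne0$, the boundary condition determines $f_\ell^0$ after a division by $\sin k_\ell$. By the divisors (a), $|\sin k_\ell|\ge\jl^{-\tau}/C$.

Hence $f$ is real and $f\in\cS(\eta;C^0)$. The equation expresses $\xi$-derivatives through $\varphi$-derivatives, so $f\in\cS(\eta)$. By (\ref{Tpm}), $\hat w=f\circ\Psi$ solves the second equation. It has equal values at $\xi=\pm1$ because $\alpha$ is even in $\xi$.

In the third equation put $\hat W=UH$. It becomes
$$U\big(D_\omega H+[\Lambda+Z,H]-\hat Z\big)+\fP_3H\simeq g_3\quad\mbox{in }\mathfrak H,$$
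where $g_3\in\cS(\eta;\mathfrak H)$ by (\ref{T2}). Let $-\hat Z$ be the block diagonal part of the mean of $U^{-1}g_3$. Using the divisors (c), solve
$$D_\omega H+[\Lambda+Z,H]=\Pi U^{-1}g_3+\hat Z$$
block by block, with $\Pi H=H$ and with the diagonal blocks of $H$ having mean zero. The factor $1/\langle n\rangle$ in (\ref{inv}) gives $H\in\cS(\eta;\mathfrak H^1)$. Thus $\hat W\in\cS(\eta;\mathfrak H^1)$, and $\fP_3H\simeq0$ in $\mathfrak H$.

No step of the construction of $\hat X$ involves $\eta$ or $(M_s)$. Lemma \ref{step} is proved, and with it Theorems \ref{main} and \ref{dens}.\QED

\bigskip
\noindent{\bf\Large Appendix}\medskip

Auxiliary letters in the appendices are independent of those in Sections 3--5.\medskip

\noindent{\bf A. Proof of Proposition \ref{indep}}\medskip

{\bf Continuation to $R<1$.} Put
$$x=\frac rR,\quad x_0=\frac1R,\quad E=-R^3\lambda,\quad p=x^{2-\nu}|x-1|^\nu,\quad w=\frac{px}{x-1}.$$
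By (\ref{L}), the equation $\mathcal Ly=\lambda y$ is equivalent to
$$h=(xpy)'/w,\qquad h'=-Exy .$$
For $E\ne0$ the eigenvalue problem is therefore
\begin{equation}\label{heq}
(ph')'=-Ewh,\qquad h\mbox{ holomorphic at }x=1,\qquad h'(x_0)=0 .
\end{equation}
With $x=1+(x_0-1)\zeta$, $0\le\zeta\le1$, the equation for $y$ is
\begin{equation}\label{zeq}
-\zeta y_{\zeta\zeta}-\frac{\nu-3+4x}{x}y_\zeta-\frac{(3-\nu)(x_0-1)}{x^2}y=(x_0-1)E\,xy .
\end{equation}
This is a Sturm--Liouville problem of the kind treated in Section 2, and it depends analytically on $x_0\in(0,\infty)$. Its eigenvalues $(x_0-1)E_j$ are simple, hence analytic in $x_0$. They equal $\mu_j^2/4$ at $x_0=1$. They are positive elsewhere too, since $\int_1^{x_0}wh^2=E\int_1^{x_0}x^2py^2$. So
$$\Omega_j=\sqrt{(x_0-1)E_j}\int_0^1\sqrt{x/\zeta}\,d\zeta$$
is analytic on $0<x_0<\infty$. Suppose that a finite relation
\begin{equation}\label{rel}
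\sum_{j\ge1}c_j\Omega_j=c_0
\end{equation}
holds on some interval. Then it holds for all $x_0>0$. Put $\epsilon=1/x_0$ and $k_j=x_0\sqrt{E_j}$. As $x_0\to\infty$,
\begin{equation}\label{Om}
\Omega_j=\sqrt{E_j}\int_1^{x_0}\sqrt{\frac x{x-1}}\,dx=k_j\Big(1+\frac\epsilon2\log x_0+O(\epsilon)\Big).
\end{equation}

{\bf The limit $x_0\to\infty$.} For $x>1$ let $H=\int_x^\infty dx/p=x^{-1}+\frac\nu2x^{-2}+\cdots$. Write $h=A+BH$ and $ph'=-B$. Then
$$\binom AB'=E\,\mathsf W\binom AB,\qquad
\mathsf W=w\begin{pmatrix}-H&-H^2\\1&H\end{pmatrix},\qquad w=x^2\Big(1-\frac1x\Big)^{\nu-1}.$$
The matrix $\mathsf W$ is holomorphic in $|x|>1$. Let $\mathsf Y(x,E)$ be the fundamental matrix with $\mathsf Y(2,E)=1$. For small $E$ its monodromy is near the identity. Hence
$$\mathsf Y=\mathsf P(x,E)\,x^{EK(E)},$$
where $K$ is holomorphic, $\mathsf P$ is holomorphic and single-valued in $|x|>1$, and $K(0)$ is the coefficient of $1/x$ in $\mathsf W$. Expanding $\mathsf W$, we find
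\begin{equation}\label{K}
K_{12}(0)=-1,\qquad K_{21}(0)=-\frac{(\nu-1)(\nu-2)(\nu-3)}6,
\end{equation}
and $K_{22}(0)=-K_{11}(0)=1/3$ when $\nu=1$.

By Picard iteration, the $(a,b)$ entry of the coefficient of $E^n$ in $\mathsf Y$ is $O(x^{2n+a-b})$. Its leading term is that of the model $p=w=x^2$. The coefficients of $x^{-EK(E)}$ grow only logarithmically, so $\mathsf P$ has the same bounds and the same leading terms. The Laurent expansion of $\mathsf P$ then shows that
$$f(\epsilon,k)=\epsilon\,\mathsf P_{21}(1/\epsilon,\epsilon^2k^2),\qquad g(\epsilon,k)=\mathsf P_{22}(1/\epsilon,\epsilon^2k^2)$$
are holomorphic near $\{0\}\times\mathbb C$. The model solutions $\sin(\sqrt Ex)/(\sqrt Ex)$ and $\cos(\sqrt Ex)/x$ give
$$f(0,k)=\frac{\sin k}k-\cos k,\qquad g(0,k)=\cos k+k\sin k .$$
The positive zeros $\kappa_1<\kappa_2<\cdots$ of $f(0,\cdot)$ are simple, and $g(0,\kappa_j)\neq0$.

The solution $h$ which is holomorphic at $1$, with $h(1)=1$, corresponds to $\mathsf Y\mathsf v(E)$, where $\mathsf v$ is entire and $\mathsf v(0)=(1,0)^T$. Let $\varrho(t,E)$ be the second component of $e^{tK(E)}\mathsf v(E)$ divided by the first. For bounded $k=x_0\sqrt E$ and large $x_0$, the condition $B(x_0)=0$ becomes
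\begin{equation}\label{sec}
f(\epsilon,k)+\epsilon\,g(\epsilon,k)\,\varrho(uk^2,\epsilon^2k^2)=0,\qquad u=\epsilon^2\log x_0 .
\end{equation}
The double root $k=0$ corresponds to $h=1$, $E=0$. By Hurwitz's theorem and the implicit function theorem, $k_j=\mathcal K_j(\epsilon,u)$, where $\mathcal K_j$ is holomorphic near $(0,0)$ and $\mathcal K_j(0,u)=\kappa_j$.

In particular $k_j=\kappa_j+O(\epsilon)$. Insert this in (\ref{Om}) and (\ref{rel}). The constant terms give $c_0=\sum c_j\kappa_j$, and the terms $\epsilon\log x_0$ give $\sum c_j\kappa_j=0$. Thus
$$c_0=0,\qquad \sum c_j\sqrt{|E_j|}=0 .$$

{\bf The case $\nu\ne2,3$.} The monomials $\epsilon^a(\epsilon^2\log x_0)^b$ have distinct orders of magnitude. So $\sum c_j\mathcal K_j(\epsilon,u)=0$ for independent $\epsilon$ and $u$. We claim that, for some integer $l\ge0$,
\begin{equation}\label{claim}
\varrho(t,E)-\varrho(0,E)=E^l\delta(t)+O(E^{l+1}),\qquad\delta\mbox{ not a polynomial}.
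\end{equation}
To see this we use the Riccati equation
$$\varrho_t=K_{21}+(K_{22}-K_{11})\varrho-K_{12}\varrho^2,\qquad\varrho(0,0)=0 .$$
If $\nu\ne1,2,3$, then (\ref{K}) shows that $\varrho(t,0)$ is not constant. It is not a polynomial either, because of the quadratic term. So $l=0$ will do.

If $\nu=1$, then $\varrho(t,0)=0$. Suppose that $\varrho$ were independent of $t$ for all small $E$. Then continuation along a large circle would multiply $h$ by a constant. Since $h$ is holomorphic at $1$, so would continuation around $x=0$. Both exponents there are $0$, so $h$ would be holomorphic at $0$. Then (\ref{heq}) would give
$$\int_0^1x(1-x)h'^2dx=-E\int_0^1x^2h^2dx,$$
which is impossible for $E>0$. Hence the expansion in (\ref{claim}) holds with some $l\ge1$ and $\delta\not\equiv0$. The Riccati equation gives $\delta'=\mbox{const}+\frac23\delta$ and $\delta(0)=0$. So $\delta$ is not a polynomial, and the claim is proved.

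By (\ref{sec}) and (\ref{claim}),
$$\mathcal K_j(\epsilon,u)-\mathcal K_j(\epsilon,0)=\epsilon^{2l+1}g_j\,\delta(u\kappa_j^2)+O(\epsilon^{2l+2}),\qquad
g_j=-\kappa_j^{2l}\frac{g(0,\kappa_j)}{f_k(0,\kappa_j)}\ne0 .$$
Therefore $\sum c_jg_j\kappa_j^{2n}=0$ for infinitely many $n$. The $\kappa_j$ are distinct, so all $c_j$ vanish.\medskip

{\bf The cases $\nu=2,3$.} Here we continue through $x_0=0$ instead. Put $z=1-x$, $z_0=1-x_0$ and $\sigma=\sqrt{-E}$. Let $(F,a)=(h,2)$ if $\nu=2$, and $(F,a)=(y,4)$ if $\nu=3$. Then
$$zF''+aF'+\sigma^2(1-z)F=0,\qquad F=e^{-\sigma z}M(\alpha,a,2\sigma z),\qquad\alpha=\frac{a-\sigma}2,$$
where $M$ is Kummer's function. The boundary condition is $F'(z_0)=0$ if $\nu=2$, and $F(z_0)=0$ if $\nu=3$. For any $z_0>0$, each root $\sigma>0$ of this condition is simple, because
$$\sigma^2\int_0^{z_0}z^{a-1}(1-z)F^2dz=\int_0^{z_0}z^aF'^2dz>0 .$$

Along a branch $\sigma_j(z_0)$, the number of zeros of $F$ in $(0,z_0]$ is constant and positive. Now $F$ has no positive zero if $0<\sigma\le a$, and it has arbitrarily many in $(0,1/2)$ if $\sigma$ is large. So $\sigma_j$ stays in a compact subset of $[a,\infty)$ for $z_0\ge1/2$. Hence the $\sigma_j$ continue analytically to all $z_0>0$. They remain distinct and satisfy $\sum c_j\sigma_j=0$.

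By the asymptotic expansion of $M$ \cite[(13.2.41), (13.7.3)]{NIST}, the boundary condition for large $z_0$ takes the form
$$\frac1{\Gamma(\alpha)}=\pm\frac{e^{\ii\pi\alpha}}{\Gamma(a-\alpha)}(2\sigma z_0)^\sigma e^{-2\sigma z_0}\big(1+O(1/z_0)\big).$$
This holds uniformly, with holomorphic remainder, for complex $\sigma$ near that compact set. So $\sigma_j$ tends to a zero $\sigma_j^\infty$ of $1/\Gamma(\alpha)$. These zeros are simple, so the limits $\sigma_j^\infty$ are distinct by Rouch\'e's theorem. Moreover
$$|\sigma_j-\sigma_j^\infty|=\exp\big(-(2\sigma_j^\infty+o(1))z_0\big).$$
As the rates are distinct, the relation $\sum c_j(\sigma_j-\sigma_j^\infty)=0$ forces all $c_j$ to vanish.\QED

\noindent{\bf B. Proof of Proposition \ref{sharp}}\medskip

By (\ref{zeq}), $\sqrt{\lambda_3/\lambda_1}$ is continuous in $(\nu,R)$ and tends to $\mu_3/\mu_1$ as $R\to1$. From the tables in \cite{Watson},
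$$\frac{\mu_3}{\mu_1}=\frac{13.015\ldots}{6.380\ldots}>2\quad(\nu=3),\qquad
\frac{\mu_3}{\mu_1}=\frac{14.372\ldots}{7.588\ldots}<2\quad(\nu=4).$$
So for each $R$ near $1$ there is $\nu\in(3,4)$ with $\lambda_3=4\lambda_1$.

Let $f$ and $g$ be the multiples of $\Phi_1$ and $\Phi_3$ which equal $1$ at $r=R$. Suppose that the conclusion of Theorem \ref{main} holds. Test the equation $\varpi^2Y_{\varphi\varphi}+\mathcal N(Y)=0$ with $g\cos2\varphi$. The linear part contributes $(\lambda_3-4\varpi^2)O(\varepsilon^2)=O(\varepsilon^4)$. The terms of order $\varepsilon^2$ therefore give
$$T:=\int_1^RD^2\mathcal N(0)(f,f)\,g\,\rho r^4dr=0 .$$

Suppose that this happens along a sequence $R\to1$. We may assume that $\nu$ converges. We have
$$\int_1^R\mathcal N(y)g\rho r^4dr=\int_1^R\Big(-PJ^{-\gamma}\partial_r\big(r^3(1+y)^2g\big)+\frac{\nu\rho rg}{(1+y)^2}\Big)dr .$$
In the variable $\zeta=(R-r)/(R-1)$, each $r$-derivative produces a factor $(R-1)^{-1}$. The term with three derivatives dominates, and
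$$(R-1)^{1-\nu}T\longrightarrow(\gamma+1)\int_0^1\zeta^{\nu+1}f'^2g'\,d\zeta .$$
In the limit, $\zeta f''+(\nu+1)f'+\mu f=0$ with $\mu=\mu_1^2/4$, the function $g$ satisfies the same equation with $4\mu$, and $f(1)=g(1)=0$. These equations give
$$\big(\zeta^{\nu+2}f'^2g'+4\mu\zeta^{\nu+1}ff'g-\mu\zeta^{\nu+1}f^2g'\big)'=-(2\nu+1)\zeta^{\nu+1}f'^2g' .$$
So the last integral equals $-f'(1)^2g'(1)/(2\nu+1)$, which is not zero. This contradicts $T=0$.\QED

\end{document}
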